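\documentclass[a4paper,UKenglish,cleveref,autoref,thm-restate]{lipics-v2021}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{cite}

\newcommand{\calF}{\mathcal{F}}
\newcommand{\vecr}{\mathbf{r}}
\newcommand{\vecy}{\mathbf{y}}
\newcommand{\classNP}{\textsf{NP}}
\newcommand{\classP}{\textsf{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\tbl}{tab}

\title{Tight Inapproximability of Rescues in Financial Networks and of Target Set Selection}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\titlerunning{Tight Inapproximability of Rescues and Target Set Selection}
\authorrunning{Claude}
\Copyright{Claude}
\ccsdesc[500]{Theory of computation~Problems, reductions and completeness}
\keywords{Financial Networks, Claims Trade, Bailouts, Target Set Selection, Hardness of Approximation}
\ArticleNo{0}
\nolinenumbers

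\renewcommand{\paragraph}[1]{\medskip \noindent \textsf{\textbf{#1}} $\,$}

\begin{document}

\maketitle

\begin{abstract}
In a financial network with default cost, a small amount of well-placed liquidity can avert a large number of defaults. We determine how well such a rescue can be approximated. For every fixed positive default cost and every $\eps>0$, it is \classNP-hard to distinguish two kinds of networks with $n$ banks. In the first, a claims trade with total return $n^\eps$ rescues almost all banks and is highly profitable for the buyer. In the second, spending any amount $B$ rescues at most $n^\eps B$ banks, even in an outright bailout. The cheapest bailout of a given bank is \classNP-hard to approximate within $n^{1-\eps}$, so giving every bank the same amount is essentially the best approximation algorithm. The same factor applies to the cheapest bailout that excludes self-fulfilling defaults, and to the smallest shock that ruins the system.

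We obtain these results by settling the approximability of two classical problems. Target Set Selection is \classNP-hard to approximate within $n^{1-\eps}$, even in undirected graphs of degree at most four with thresholds at most two. The same holds for the minimum satisfying assignment of a monotone circuit of size $n$. For Target Set Selection, the previous bounds were $2^{\log^{1-\eps}n}$ under a worst-case assumption and $n^{1/2-\eps}$ under a conjecture on planted dense subgraphs. Our reductions are deterministic and do not use the PCP theorem.
\end{abstract}

\section{Introduction}

Default destroys value. A bank that misses its liabilities by a small margin loses a constant fraction of its assets, and the loss can push its creditors into default as well. The same mechanism makes rescues attractive, since a small transfer to the right banks can undo a long cascade. A basic task of a regulator is to find these banks and to spend little money on them.

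The standard model for this task is the one of Eisenberg and Noe~\cite{EN01}, with default cost as introduced by Rogers and Veraart~\cite{RV13}. The money can come from outside in a \emph{bailout}. It can also come from a bank $w$ in the network, which makes \emph{donations} or buys distressed claims in a \emph{claims trade}~\cite{HVW24} and expects to be repaid through the network. Hoefer, Huth and Wilhelmi~\cite{HHW25} gave efficient algorithms for trades and donations with a single recipient. For several recipients, they showed that default cost makes exact optimization \classNP-hard. Jackson and Pernoud~\cite{JP24} reached a similar conclusion for bailouts.

Hardness of exact optimization need not worry a regulator, who might gladly pay a multiple of the optimal amount to stop a crisis. The relevant question is how large this multiple has to be. A factor of $n$, the number of banks, is trivial: give the entire optimal budget to every bank. In this paper, we show that essentially nothing better is possible.

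The question is not specific to finance. Its combinatorial core is \emph{Target Set Selection}. Here a node of a graph becomes active once enough of its neighbors are active, and one seeks a smallest set of seeds that activates all nodes. This is the basic optimization problem for threshold contagion, and a polynomial gap has remained between its trivial approximation ratio and all known lower bounds. We close this gap, too.

\paragraph{Contribution and Outline.}
Section~\ref{sec:model} defines the model and records the trivial upper bound. All lower bounds below hold for every constant $\eps>0$.

In Section~\ref{sec:circuits} we consider monotone circuits and ask for the smallest number of inputs that must be set to 1 to obtain output 1. We show that this number is \classNP-hard to approximate within $N^{1-\eps}$ in circuits of size $N$ (Corollary~\ref{cor:mmsa}). The input of our circuit describes a short list of partial assignments to a formula, and the circuit searches the list for a satisfying one. The difficulty is that a circuit without negation cannot select one item from a list. It can only superimpose items, and a superposition of wrong assignments can look like a correct one. Our main tool is Lemma~\ref{lem:exists}. It stores the list in many hash tables at once and takes the conjunction of the answers from all tables. Collisions can only turn an answer from 0 into 1, so one collision-free table makes the result exact. Since no error remains, the step can be repeated polynomially often.

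In Section~\ref{sec:cascades} we turn to cascades, where seeds can be placed anywhere, including the interior of a circuit. We arrange copies of the circuit along the lines of a grid and bound the effect of arbitrary seeds by a dimension argument. In the resulting graph with $N$ nodes, either $N^\eps$ seeds activate everything, or no seed set at all grows by more than a factor $N^\eps$. It is \classNP-hard to tell which (Theorem~\ref{thm:cascade}). Hence, Target Set Selection is \classNP-hard to approximate within $n^{1-\eps}$ in undirected graphs with $n$ nodes. This holds for bounded degree, for every uniform threshold $\theta\ge2$, and for majority thresholds (Corollary~\ref{cor:tss}).

In Section~\ref{sec:rescue} we apply the construction to financial networks with any fixed positive default cost. The cheapest bailout of a given bank is \classNP-hard to approximate within $n^{1-\eps}$, even in acyclic networks. For multi-trades of outgoing edges and multi-donations, it is \classNP-hard to decide whether the buyer can rescue almost all banks at a large profit, or loses almost all of whatever it spends (Theorem~\ref{thm:rescue}). The factor $n^{1-\eps}$ also applies to bailouts that guarantee solvency in every fixed point, and to the smallest shock that ruins all debtors (Theorems~\ref{thm:freeze} and~\ref{thm:shock}). For bailouts and shocks, the exponent is optimal.

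\paragraph{Related Work.}
Claims trades were formalized in~\cite{HVW24} and extended to fractional trades and default cost in~\cite{HHW25}. The latter paper is our starting point. Without default cost, it computes optimal multi-donations in polynomial time, so our assumption of positive default cost is necessary. Its hardness proof is a reduction from Set Packing and concerns exact optimization. Maximal and minimal clearing states can be computed in polynomial time~\cite{RV13,BHH26}.

Jackson and Pernoud~\cite{JP24} study the cheapest bailout that makes all banks solvent in the worst fixed point, and prove that finding it is \classNP-hard. Algorithms and hardness results for other bailout objectives appear in~\cite{EW21,KM22,PK22}. Hemenway and Khanna~\cite{HK16} show hardness of estimating the number of failures that a small shock can cause in a related model. We are not aware of an earlier result in this literature that excludes a polynomial increase of the budget assuming only $\classP\ne\classNP$.

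Kempe, Kleinberg and Tardos~\cite{KKT03} showed that, for fixed thresholds, the number of nodes activated by $k$ seeds is hard to approximate within $n^{1-\eps}$. This relies on the algorithm being held to the budget $k$ and gives no comparable bound on the number of seeds. For Target Set Selection, Chen~\cite{Chen09} excluded a ratio of $2^{\log^{1-\eps}n}$ unless \classNP\ has quasi-polynomial algorithms. Charikar, Naamad and Wirth~\cite{CNW16} excluded $n^{1/2-\eps}$ under an average-case conjecture on planted dense subgraphs. To our knowledge, \classNP-hardness was open for every polynomial factor.

For the minimum monotone satisfying assignment, PCP-based reductions give hardness within $2^{\log^{1-o(1)}N}$, already for formulas~\cite{ABMP01,DS04}; see also~\cite{Hirahara22}. For every constant depth there is an approximation ratio polynomially smaller than $N$~\cite{CMV23}. Two works are closest to our technique. Umans~\cite{Umans99} encoded assignments by their neighborhoods in a disperser. He obtained a polynomial gap for a variant in which the accepted family of sets is monotone but the circuit need not be. We use this encoding, with the expanders of Guruswami, Umans and Vadhan~\cite{GUV09}. However, a cascade cannot simulate negations, and removing them is our main step. Marx~\cite{Marx13} used a conjunction over a family of perfect hash functions to prove parameterized inapproximability for monotone circuits. His reduction takes time exponential in the solution size. We use such a conjunction in every step of a search and keep the size polynomial. Finally, the grid argument in Section~\ref{sec:cascades} builds on the analysis of line percolation by Balister, Bollob\'as, Lee and Narayanan~\cite{BBLN18}.

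\section{Model and Preliminaries}
\label{sec:model}

\subsection{Rescues and Cascades}

\paragraph{Network Model.}
A financial network $\calF$ has a set $V$ of $n$ banks and a set $E$ of directed edges. An edge $(b,b')$ is a claim with debtor $b$, creditor $b'$ and positive integer liability $\ell_{(b,b')}$. Bank $b$ has integer external assets $a^x_b\ge0$, and $L_b$ is the sum of liabilities of its outgoing edges. A bank in default keeps a fraction $\delta$ of its assets and distributes it proportionally. Throughout the paper, $\delta\in[0,1)$ is an arbitrary fixed rational number.

For recovery rates $\vecr\in[0,1]^V$, define the \emph{gross assets} $g_b$ and a map $\Phi$ by
\[
 g_b(\vecr)=a^x_b+\sum_{(b',b)\in E} r_{b'}\,\ell_{(b',b)},
 \qquad
 \Phi(\vecr)_b=\begin{cases}1&\text{if } g_b(\vecr)\ge L_b,\\ \delta\, g_b(\vecr)/L_b&\text{otherwise.}\end{cases}
\]
In the first case $b$ is \emph{solvent} and has assets $a_b=g_b$. In the second it is \emph{in default} and has assets $a_b=\delta g_b$. The map $\Phi$ is monotone. By Tarski's theorem it has a greatest fixed point, the \emph{clearing state}, and a least fixed point, the \emph{minimal clearing state}. Every $\vecr$ with $\vecr\le\Phi(\vecr)$ lies below the former, and every $\vecr$ with $\Phi(\vecr)\le\vecr$ lies above the latter. Both are non-decreasing in the external assets, and they coincide in acyclic networks. We use the clearing state unless stated otherwise.

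\paragraph{Bailouts and Shocks.}
A \emph{bailout} is a real vector $\vecy\ge0$ that is added to the external assets. It \emph{rescues} the banks that are in default before and solvent afterwards. A \emph{shock} is a vector $\vecy$ with $0\le y_b\le a^x_b$ that is subtracted from the external assets. In both cases the \emph{size} is $\sum_b y_b$.

\paragraph{Claims Trades and Donations.}
We follow~\cite{HHW25}. In a \emph{multi-donation}, a bank $w$ transfers part of its external assets to other banks. In a \emph{multi-trade of outgoing edges} of a debtor $u$, the buyer $w$ takes over a fraction $\beta_i\in[0,1]$ of each claim $(u,v_i)$. It pays $v_i$ a return $\rho_i\in[0,\beta_i\ell_{(u,v_i)}]$ from its external assets. The \emph{size} of either operation is the total amount that $w$ transfers. The operation is \emph{Pareto-positive} if neither $w$ nor any creditor $v_i$ (for donations, any bank) loses assets, and one of the latter gains strictly.

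\paragraph{Example.}
Let $\delta=1/2$. Bank $b$ has external assets 9 and owes 10 to $v$. Bank $v$ has no external assets and owes 10 to $w$, which has external assets 1. Then $b$ pays $4.5$, $v$ pays $2.25$, and $a_w=3.25$. Rescuing $v$ by a direct transfer costs $5.5$. If $w$ instead donates 1 to $b$, both $b$ and $v$ become solvent, and the assets of $w$ rise to 10. \hfill$\blacksquare$

\paragraph{Threshold Graphs.}
A \emph{threshold graph} is a directed graph with an integer threshold $\theta_b\ge1$ at every node $b$. Starting from a set $A$ of active \emph{seeds}, a node $b$ becomes active once $\theta_b$ of its predecessors are active. We write $\cl(A)$ for the final set of active nodes. The graph is \emph{binary} if all in- and out-degrees are at most 2, all thresholds are at most 2, and every node with threshold 2 has two predecessors. In undirected graphs, neighbors take the role of predecessors. \emph{Target Set Selection} asks for a smallest $A$ that activates all nodes.

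\paragraph{Monotone Circuits.}
A \emph{monotone circuit} $C$ consists of inputs and of AND and OR gates with fan-in at most 2. Its \emph{size} is the number of inputs and gates. We identify an assignment to its $I$ inputs with the set $S\subseteq[I]$ of inputs that are 1, and write $S_k$ for the $k$-th input. The smallest size of an accepted set is $\opt(C)$. We use the constants 0 and 1 in intermediate steps. They can be eliminated whenever the computed function is not constant.

\subsection{Structural Preliminaries}

We first record the upper bound. By a \emph{goal} we mean that a given set of banks, or at least a given number of banks, is solvent. The goal may refer to the clearing state or to the minimal clearing state.

\begin{proposition}
\label{prop:upper}
For every goal, one can compute in polynomial time a bailout that attains it and has size at most $n\lceil B\rceil$, where $B$ is the size of any bailout that attains it. The same holds for shocks that drive a given set or number of banks into default, if such a shock exists.
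\end{proposition}
\begin{proof}
Consider the bailout that gives the same integer amount $t$ to every bank. The set of solvent banks grows with $t$, and it contains all banks for $t=\max_b L_b$. Binary search with the clearing algorithms of~\cite{RV13,BHH26} finds the smallest $t$ that attains the goal. A bailout of size $B$ gives at most $B$ to each bank, so $t\le\lceil B\rceil$. For shocks, use $y_b=\min\{t,a^x_b\}$.
\end{proof}

The only non-elementary ingredient of our reductions is the following expander. It is the case of expansion $D/2$ in the construction of~\cite{GUV09}.

\begin{theorem}[Guruswami, Umans and Vadhan~\cite{GUV09}]
\label{thm:guv}
Fix $\alpha>0$. For all integers $\nu$ and $2\le K\le2^\nu$ there are integers $D=O\bigl((\nu\log K)^{1+1/\alpha}\bigr)$ and $M\le D^2K^{1+\alpha}$, and a map $\Gamma$ with the following properties. It assigns to each $z\in\{0,1\}^\nu$ a non-empty set $\Gamma(z)\subseteq[M]$ of size at most $D$, computable in time polynomial in $\nu$. For every set $Z$ of $K$ strings, $\bigl|\bigcup_{z\in Z}\Gamma(z)\bigr|\ge KD/2$.
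\end{theorem}

All our reductions start from satisfiability of a Boolean formula $\varphi$. By padding $\varphi$, we may assume that all constructed instances are larger than any given constant.

\section{Monotone Circuits}
\label{sec:circuits}

In this section, we create a gap that is almost as large as the number of inputs. The size of the circuit can be a large polynomial, which will turn out to be harmless.

\begin{theorem}
\label{thm:circuit}
For every $\gamma\in(0,1/2)$ there are a constant $c$ and a polynomial-time algorithm that maps a formula $\varphi$ to a monotone circuit $C$ without constants, with $I\ge|\varphi|$ inputs and size at most $I^c$, such that
\begin{enumerate}
\item if $\varphi$ is satisfiable, then $\opt(C)\le I^\gamma$;
\item otherwise, $\opt(C)\ge I^{1-\gamma}$.
\end{enumerate}
\end{theorem}

\subsection{Storing a Small Set}

Fix integers $\nu$ and $K$. We show how a monotone circuit can work with a set of at most $K$ strings from $\{0,1\}^\nu$. We read strings as integers and hash them modulo primes, as in~\cite{FKS84}. Let $P$ be the set of the first $\nu K^2$ primes. These primes are bounded by a polynomial in $\nu$ and $K$.

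\begin{definition}
The \emph{table} $\tbl(Z)$ of a set $Z\subseteq\{0,1\}^\nu$ has a Boolean entry $(p,q,j,\sigma)$ for all $p\in P$, $0\le q<p$, $j\in[\nu]$ and $\sigma\in\{0,1\}$. The entry is 1 if and only if some $z\in Z$ satisfies $z\equiv q \pmod p$ and $z_j=\sigma$. The $2\nu$ entries with the same pair $(p,q)$ form a \emph{bucket}.
\end{definition}

A \emph{test} is a circuit $h(z,S)$ of AND and OR gates whose leaves are constants, literals $z_j$ and $\neg z_j$, and unnegated variables $S_k$. By De Morgan's laws, every Boolean circuit in $z$ alone can be rewritten as a test of at most twice the size. Conjunctions and disjunctions of tests are tests.

\begin{lemma}
\label{lem:exists}
Given a test $h$, one can construct in time polynomial in $\nu$, $K$ and $|h|$ a monotone circuit $h^\exists$ such that, for all $S$ and all $Z$ with $|Z|\le K$,
\[
 h^\exists(\tbl(Z),S)=\bigvee_{z\in Z}h(z,S).
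\]
\end{lemma}
\begin{proof}
For every bucket $(p,q)$ take a copy of $h$. Replace the literal $z_j$ by the entry $(p,q,j,1)$ and the literal $\neg z_j$ by the entry $(p,q,j,0)$. Let $h_{p,q}$ be the conjunction of this copy with the disjunction of the entries $(p,q,1,0)$ and $(p,q,1,1)$. The circuit $h_{p,q}$ is monotone, and it outputs 0 if no string falls into the bucket. We define
\[
 h^\exists=\bigwedge_{p\in P}\ \bigvee_{q=0}^{p-1} h_{p,q}.
\]

First suppose $h(z,S)=1$ for some $z\in Z$. Consider any $p\in P$ and let $q=z\bmod p$. Every literal that is true under $z$ was replaced in $h_{p,q}$ by an entry of value 1. Other strings in the bucket can only set further entries to 1. Hence $h_{p,q}=1$. This holds for every $p$, so $h^\exists=1$.

Conversely, suppose $h^\exists=1$. The product of all positive differences between elements of $Z$ is smaller than $2^{\nu K^2}$, so it has fewer than $\nu K^2$ prime factors. Thus, the elements of $Z$ have pairwise distinct residues modulo some $p\in P$. For this $p$, there is a $q$ with $h_{p,q}=1$. Exactly one string $z\in Z$ falls into the bucket $(p,q)$. The entries of the bucket are then precisely the values of the literals under $z$, and so $h(z,S)=1$.
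\end{proof}

\subsection{Searching for a Satisfying Assignment}

The circuit builds assignments bit by bit. It keeps a partial assignment only if the input contains its entire neighborhood in the expander. For small inputs few candidates survive, and Lemma~\ref{lem:exists} applies in every step.

\begin{proof}[Proof of Theorem~\ref{thm:circuit}]
By adding unused variables, we regard $\varphi$ as a formula in $\nu\ge|\varphi|$ variables. We apply Theorem~\ref{thm:guv} with $\alpha=\gamma/2$ and $K=\nu^\kappa$ for a constant integer $\kappa$. For large $\nu$ we have $\log K\le\nu$, so $D$ is bounded by a polynomial in $\nu$ that does not depend on $\kappa$. Hence, we can choose $\kappa$ such that $K^{\gamma/2}\ge4\nu D^2$. Let $I=\lceil D^2K^{1+\alpha}\rceil\ge M$. Then $I$ is polynomial in $\nu$, and
\begin{equation}
\label{eq:parameters}
 \nu D\le K^\gamma\le I^\gamma<I^{1-\gamma}\le 2D^2K^{1-\gamma/2}\le K/2 .
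\end{equation}

\paragraph{The Search.}
An input $S\subseteq[I]$ \emph{covers} a string $z$ if $\Gamma(z)\subseteq S$. Let $z[i\leftarrow\tau]$ be the string $z$ with bit $i$ set to $\tau$. Define $Z_0=\{0^\nu\}$ and, for $i=1,\ldots,\nu$,
\[
 Z_i=\bigl\{\,z[i\leftarrow\tau] \;\bigm|\; z\in Z_{i-1},\ \tau\in\{0,1\},\ S\text{ covers } z[i\leftarrow\tau]\,\bigr\}.
\]
We call $S$ \emph{small} if $|S|<K/2$. By Theorem~\ref{thm:guv}, a small set covers fewer than $K$ strings. Thus, $|Z_i|\le K$ for all $i$ whenever $S$ is small.

\paragraph{The Circuit.}
For $i\in[\nu]$ and a table entry $e=(p,q,j,\sigma)$, write $z^\tau=z[i\leftarrow\tau]$ and consider
\[
 h_{i,e}(z,S)=\bigvee_{\tau\in\{0,1\}}\Bigl(\bigl[z^\tau\equiv q \ (\mathrm{mod}\ p)\bigr]\wedge\bigl[z^\tau_j=\sigma\bigr]\wedge\bigwedge_{k\in[I]}\bigl(\bigl[k\notin\Gamma(z^\tau)\bigr]\vee S_k\bigr)\Bigr).
\]
Each condition in square brackets depends on $z$ alone and is decidable in polynomial time. The variables $S_k$ are not negated. Therefore, $h_{i,e}$ is a test that we can construct in polynomial time. By definition, entry $e$ of $\tbl(Z_i)$ equals $\bigvee_{z\in Z_{i-1}}h_{i,e}(z,S)$.

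The circuit $C$ starts with the constant vector $\tbl(Z_0)$ and has $\nu$ stages. Stage $i$ applies the circuits $h_{i,e}^\exists$, one for each entry $e$, to $S$ and the vector produced by the previous stage. If $S$ is small, then Lemma~\ref{lem:exists} and induction show that stage $i$ produces exactly $\tbl(Z_i)$. Finally, we view $\varphi$ as a test and apply $\varphi^\exists$ to the last vector. The output of $C$ is the disjunction of this value with $\bigwedge_{k\in[I]}S_k$, which is 0 for small $S$. Consequently,
\begin{equation}
\label{eq:accept}
 \text{a small set $S$ is accepted}\quad\Longleftrightarrow\quad Z_\nu\text{ contains a satisfying assignment of }\varphi .
\end{equation}
The circuit consists of polynomially many parts of polynomial size. Since $I\ge\nu$, its size is at most $I^c$ for a constant $c$. It accepts $[I]$ and rejects the empty set, which covers no string. Hence, constants can be eliminated.

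\paragraph{The Gap.}
Suppose $z$ satisfies $\varphi$. Let $S$ be the union of the sets $\Gamma(z_1\cdots z_i0^{\nu-i})$ for $i\in[\nu]$. By~\eqref{eq:parameters}, $|S|\le\nu D\le I^\gamma$, and $S$ is small. Each $Z_i$ contains $z_1\cdots z_i0^{\nu-i}$, so $S$ is accepted by~\eqref{eq:accept}. If $\varphi$ is unsatisfiable, then~\eqref{eq:accept} shows that no small set is accepted. Thus, $\opt(C)\ge K/2\ge I^{1-\gamma}$.
\end{proof}

Composing the circuit with itself makes its size almost equal to its number of inputs.

\begin{corollary}
\label{cor:mmsa}
For every $\eps>0$, it is \classNP-hard to approximate $\opt(C)$ within a factor $N^{1-\eps}$ for monotone circuits $C$ of size $N$.
\end{corollary}
\begin{proof}
Let $C_1=C$ be the circuit of Theorem~\ref{thm:circuit}. Obtain $C_{t+1}$ by feeding each input of $C$ from its own copy of $C_t$. The copies have disjoint inputs, so $\opt(C_d)=\opt(C)^d$. For constant $d$, the size of $C_d$ is $N\le dI^{c+d-1}\le I^{c+d}$. The ratio between the two cases is at least $I^{(1-2\gamma)d}$. This exceeds $N^{1-\eps}$ if we choose first $\gamma$ small and then $d$ large.
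\end{proof}

\section{Target Set Selection}
\label{sec:cascades}

A monotone circuit is a threshold graph in which an AND gate with two predecessors has threshold 2 and all other nodes have threshold 1. However, a single seed at the output bypasses the circuit. Protecting against this by replicating the whole circuit would nearly square its size and halve the exponent. We avoid this loss and prove the following stronger statement.

\begin{theorem}
\label{thm:cascade}
For every $\eps\in(0,1/2)$ there is a polynomial-time algorithm that maps a formula $\varphi$ to two binary threshold graphs $G$ and $G^\circ$ on the same $N$ nodes, and a set $T$ of at least $N^{1-\eps}$ nodes. The graph $G$ is acyclic, the nodes in $T$ have no outgoing edges in $G$, and the following holds.
\begin{enumerate}
\item If $\varphi$ is satisfiable, then there is a set of at most $N^\eps$ seeds that activates all nodes in $G^\circ$, and at least $(1-\eps)N$ nodes in $G$, including all of $T$.
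\item Otherwise, $|\cl(A)|\le N^\eps|A|$ for every set $A$, both in $G$ and in $G^\circ$.
\end{enumerate}
\end{theorem}

A \emph{line in direction $t$} of the grid $[I]^d$ consists of $I$ points that agree in all coordinates except the $t$-th. A set of points is \emph{$k$-closed} if it contains every line of which it contains at least $k$ points. Balister et al.~\cite{BBLN18} used the polynomial method to show that $k^d$ points are needed to generate the whole grid under this rule. We need a version for all set sizes, which is similar to a bound on polynomial closures by Nie and Wang~\cite{NW15}.

\begin{lemma}
\label{lem:lines}
Let $1\le k\le I$. Every set $W\subseteq[I]^d$ is contained in a $k$-closed set $X$ with $|X|\le(I/k)^d\,|W|$.
\end{lemma}
\begin{proof}
For $j\in[I]$ let $m(j)=(1,j,\ldots,j^{k-1})\in\mathbb{R}^k$. Any $k$ of these vectors form a basis. For a point $x$ let $\mu(x)=m(x_1)\otimes\cdots\otimes m(x_d)$. Let $X$ be the set of points $x$ for which $\mu(x)$ lies in the span of $\mu(W)$. The vectors of any $k$ points of a line span the vectors of all its points, so $X$ is $k$-closed.

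Choose $k$-element subsets $U_1,\ldots,U_d$ of $[I]$ independently and uniformly. The vectors of the points in $U_1\times\cdots\times U_d$ form a tensor product of bases and are linearly independent. Hence, at most $|W|$ of these points lie in $X$. The expected number of them in $X$ is $(k/I)^d|X|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cascade}]
Apply Theorem~\ref{thm:circuit} with $\gamma=\eps/2$, and let $s\le I^c$ be the size of the circuit $C$. Fix an integer $d\ge2(c+3)/\eps$. The graph $G$ has three kinds of nodes. All thresholds are 1, except at AND gates with two predecessors.
\begin{itemize}
\item For every point $x\in[I]^d$ and $t\in\{0,\ldots,d\}$ there is a \emph{cell} $(x,t)$.
\item For every $t\in[d]$ and every line in direction $t$ there is a \emph{block}. Let $x^1,\ldots,x^I$ be the points of the line, where $x^j$ has $t$-th coordinate $j$. The block contains $I$ copies of $C$. The cell $(x^j,t-1)$ has an edge to input $j$ of every copy, and the output of copy $j$ has an edge to the cell $(x^j,t)$. If one of these cells or a node of the block has more than two of these outgoing edges, we route them through a binary tree, whose new nodes belong to the block. A block has $O(sI)$ nodes.
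\item For every point $x$, the cell $(x,d)$ starts a directed path through $sI$ further nodes, the \emph{tail} of $x$.
\end{itemize}
The set $T$ consists of the last nodes of the tails. We obtain $G^\circ$ by adding, for each $x$, an edge from the last node of the tail of $x$ to $(x,0)$. Both graphs are binary, and $G$ is acyclic.

The tails have $sI^{d+1}$ nodes in total, whereas cells and blocks have $O(dsI^d)$. For large $I$, the tails therefore contain at least $(1-\eps)N$ nodes, and $I^d\le N\le I^{d+c+2}$. In particular, $|T|=I^d\ge N^{1-\eps}$.

First assume that $\varphi$ is satisfiable, and let $C$ accept a set $S$ with $|S|\le I^\gamma$. We seed the cells $(x,0)$ with $x\in S^d$. These are at most $I^{\gamma d}\le N^\eps$ nodes. By induction on $t$, all cells $(x,t)$ with $x\in[I]^t\times S^{d-t}$ become active. Indeed, on the line through such an $x$ in direction $t$, the cells $(x^j,t-1)$ with $j\in S$ are active, so every copy of $C$ in the block accepts. Thus, all cells $(x,d)$ and all tails become active. In $G^\circ$ this activates all cells $(x,0)$, and then every node in a topological order of $G$.

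Now assume that $\varphi$ is unsatisfiable. Then every set accepted by $C$ has at least $k=\lceil I^{1-\gamma}\rceil$ elements. It suffices to consider $G^\circ$. Given a seed set $A$, let $W$ contain every point that has a seed in one of its cells or in its tail, and all points of every line that has a seed in its block. Then $|W|\le I|A|$. By Lemma~\ref{lem:lines}, there is a $k$-closed set $X\supseteq W$ with $|X|\le I^{\gamma d+1}|A|$.

We claim that every active cell and every active tail node belongs to a point of $X$. This holds for the seeds, and we proceed in the order of activation. A tail node or a cell $(x,0)$ can only be activated by a node that belongs to the same point. Consider a cell $(x,t)$ with $t\ge1$ that is activated by a block. If the block contains a seed, then $x\in W$. Otherwise, the block evaluates $C$ correctly, so at least $k$ of the cells that feed it are already active. Their points lie in $X$ and on a common line with $x$. Since $X$ is $k$-closed, $x\in X$. This proves the claim.

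A block with an active node contains a seed or is fed by an active cell. In both cases its line meets $X$. Each point of $X$ therefore accounts for at most $d+1$ cells, one tail and $d$ blocks, which are $O(dsI)$ nodes. For large $I$ we obtain
\[
 |\cl(A)|\le O(dsI)\cdot I^{\gamma d+1}|A|\le I^{c+3+\gamma d}|A|\le I^{\eps d}|A|\le N^\eps|A|. \qedhere
\]
\end{proof}

The result carries over to undirected graphs by one-way gadgets of the kind used by Chen~\cite{Chen09}.

\begin{corollary}
\label{cor:tss}
For every $\eps>0$, Target Set Selection in undirected graphs with $n$ nodes is \classNP-hard to approximate within $n^{1-\eps}$. This holds in each of the following cases:
\begin{enumerate}
\item all degrees are at most 4 and all thresholds are at most 2;
\item all thresholds equal $\theta$, for any fixed $\theta\ge2$;
\item every node $b$ has the majority threshold $\lceil\deg(b)/2\rceil$.
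\end{enumerate}
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:cascade} with a parameter $\eta<\min\{\eps,1\}/2$. Replace every edge $(a,b)$ of $G^\circ$ by four new nodes $p,q_1,q_2,r$ and the undirected edges $ap$, $pq_1$, $pq_2$, $q_1r$, $q_2r$ and $rb$. Node $r$ has threshold 2, and the other new nodes have threshold 1. The resulting graph $H$ has at most $9N$ nodes and degree at most 4.

An active node $a$ activates the whole gadget, so every target set of $G^\circ$ is one of $H$. Conversely, take a target set of $H$ and move every seed in the gadget of an edge $(a,b)$ to $a$. This gives a target set $A$ that is not larger. Consider its closure $\cl(A)$ in $G^\circ$, together with the gadgets of all edges that start in $\cl(A)$. No further node of $H$ can be activated from this set, since $b$ alone cannot activate $r$. Hence, $A$ is a target set of $G^\circ$. The optimum of $H$ is therefore at most $N^\eta$ or at least $N^{1-\eta}$, which proves the first case.

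For the second case, add $\theta-1$ hub nodes and join each node $b$ of $H$ to $\theta-\theta_b$ of them. For the third case, add four hubs, join each node $b$ of $H$ to $\deg_H(b)$ of them, and attach $2\theta_b$ new leaves to $b$. The majority threshold of $b$ is then $\deg_H(b)+\theta_b$. A seed at a leaf can be moved to its neighbor, and an unseeded leaf becomes active only after its neighbor. In both cases, seeding the hubs restores the process in $H$. Thus, the optimum does not decrease, and it increases by at most the number of hubs.
\end{proof}

\section{Rescues and Shocks}
\label{sec:rescue}

We now return to financial networks. Our main result covers claims trades, donations and bailouts at once.

\begin{theorem}
\label{thm:rescue}
Fix a rational $\delta\in[0,1)$ and $\eps\in(0,1/2)$. Given an acyclic network with $n$ banks, a debtor $u$, a bank $v$ in default and a buyer $w$, it is \classNP-hard to distinguish the following cases.
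\begin{enumerate}
\item There is a Pareto-positive multi-trade of outgoing edges of $u$ of size at most $n^\eps$ that rescues at least $(1-\eps)n$ banks including $v$, harms no bank, and increases the assets of $w$ by at least $n^{1-\eps}$. The same transfers achieve this as a multi-donation or as a bailout.
\item Every bailout, multi-donation by $w$, or multi-trade of outgoing edges of $u$ to $w$ of size $B$ rescues at most $n^\eps B$ banks, rescues $v$ only if $B>n^{1-\eps}$, and increases the payments to $w$ by at most $\eps B$.
\end{enumerate}
This holds even if all liabilities and external assets are $O(n)$.
\end{theorem}

In the second case, $w$ loses assets whenever it spends anything. We obtain the following consequence, whose first part matches Proposition~\ref{prop:upper}.

\begin{corollary}
\label{cor:rescue}
For every fixed rational $\delta\in[0,1)$ and $\eps>0$, the smallest size of a bailout that rescues a given bank is \classNP-hard to approximate within $n^{1-\eps}$. Moreover, it is \classNP-hard to decide whether any Pareto-positive multi-trade of outgoing edges, or any Pareto-positive multi-donation, exists.
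\end{corollary}

\subsection{Banks as Threshold Nodes}

Banks in default still pass on money, and transfers can be arbitrarily small. We choose the balance sheets so that neither effect disturbs the cascade.

Fix an integer $Q$ such that $J=(1-\delta)Q$ is an integer with $J\ge3$, and let $L=2Q^2$. For a binary threshold graph $G$, the network $\calF(G)$ has a \emph{node bank} for every node and one \emph{outside creditor} $o$, which has no liabilities and no external assets. Every edge of $G$ is a claim with liability $Q$. Every node bank has one more edge, to $o$, which brings its total liabilities to $L$. A node bank $b$ with $i_b$ predecessors has external assets
\begin{equation}
\label{eq:external}
 a^x_b=L-i_b\,\delta Q-\theta_bJ+2 .
\end{equation}

\begin{lemma}
\label{lem:banks}
Let $\vecy$ be a bailout in $\calF(G)$ and $A$ a set of nodes.
\begin{enumerate}
\item If $y_b\ge2J$ for all $b\in A$, then all banks in $\cl(A)$ are solvent in every fixed point.
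\item If $y_b<1$ for all nodes $b\notin A$, then all node banks outside $\cl(A)$ are in default in the minimal clearing state.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $i_b,\theta_b\le2$, we have $a^x_b\ge L-2Q$. In every fixed point, a node bank thus has recovery rate at least $\delta(1-1/Q)$ and pays at least $\delta Q-1$ on each of its edges in $G$. A solvent one pays $Q=\delta Q+J$. If $j$ predecessors of $b$ are solvent, then $b$ receives at least $i_b\delta Q+jJ-2$. By~\eqref{eq:external}, its gross assets are at least $L+(j-\theta_b)J+y_b$. Hence, $b$ is solvent if $y_b\ge2J$ or $j\ge\theta_b$. The first statement follows along the order of activation.

For the second statement, let $r_b=1$ on $\cl(A)\cup\{o\}$ and $r_b=\delta$ elsewhere. A node $b\notin\cl(A)$ has at most $\theta_b-1$ predecessors in $\cl(A)$. Its gross assets under $\vecr$ are at most $L-J+2+y_b<L$, and so $\Phi(\vecr)_b\le\delta$. Thus, $\Phi(\vecr)\le\vecr$, and the minimal clearing state lies below $\vecr$.
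\end{proof}

Note that a bailout of size $B$ has $y_b\ge1$ for at most $B$ banks.

\subsection{Claims Trades, Donations and Bailouts}

\begin{proof}[Proof of Theorem~\ref{thm:rescue}]
Apply Theorem~\ref{thm:cascade} with parameter $\eta=\eps/5$, and let $R=\lfloor N^{1-3\eta}\rfloor$. We add three banks to $\calF(G)$, so that $n=N+4$.
\begin{itemize}
\item The debtor $u$ has no external assets and no incoming edges. It owes $2J$ to every node bank.
\item The bank $v$ has no external assets. Every bank in $T$ owes $Q$ to $v$, and its liability to $o$ is reduced by $Q$. In turn, $v$ owes $R$ to $w$ and $Q|T|-R$ to $o$.
\item The buyer $w$ has external assets $2JN$ and no liabilities.
\end{itemize}
The network is acyclic and has a unique fixed point. The recovery rates of the node banks obey the same equations as in $\calF(G)$, where any payments from $u$ count as a bailout. Hence, both parts of Lemma~\ref{lem:banks} apply. Initially $u$ pays nothing, and all node banks are in default. So is $v$, whose gross assets are at most $\delta Q|T|=L_v-J|T|$. In a trade, the claims against $u$ remain worthless, so the trade has the same effect as donating its returns.

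First assume that $\varphi$ is satisfiable, and let $A$ be the seed set from Theorem~\ref{thm:cascade}. For each $b\in A$, the buyer takes over the claim $(u,b)$ at a return of $2J$. The size of this trade is at most $2JN^\eta\le n^\eps$. By Lemma~\ref{lem:banks}, it rescues at least $(1-\eta)N\ge(1-\eps)n$ banks, including all of $T$. Then $v$ is solvent as well, and its payment to $w$ rises from at most $\delta R$ to $R$. For large $N$, the assets of $w$ increase by at least $(1-\delta)R-2JN^\eta\ge n^{1-\eps}$. Since $w$ has no creditors, monotonicity shows that no bank is harmed. The banks in $A$ gain strictly.

Now assume that $\varphi$ is unsatisfiable, and consider an operation of size $B$. Let $y_b$ be the amount that a node bank $b$ or the bank $b=v$ obtains directly or through payments of $u$. Since $u$ pays no more than it is given, these amounts sum to at most $B$. By Lemma~\ref{lem:banks} and Theorem~\ref{thm:cascade}, at most $N^\eta B$ node banks become solvent.

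For a node bank $b$, let $\Delta_b\ge0$ be $Q$ times the increase of its recovery rate. If $b$ becomes solvent, then $\Delta_b\le Q$. Otherwise, summing over the predecessors $b'$ of $b$ in $G$,
\[
 \Delta_b=\frac{\delta Q}{L}\Bigl(y_b+\sum_{b'}\Delta_{b'}\Bigr)\le\frac14\Bigl(y_b+\sum_{b'}\Delta_{b'}\Bigr).
\]
Every node has at most two successors, so $\sum_b\Delta_b\le QN^\eta B+\frac14B+\frac12\sum_b\Delta_b$. Therefore, the increase $\Delta$ of the gross assets of $v$ satisfies
\[
 \Delta\le y_v+\sum_b\Delta_b\le B+2QN^\eta B+\tfrac12B\le3QN^\eta B .
\]
Bank $v$ becomes solvent only if $\Delta\ge J|T|$. This requires $B\ge(1-\delta)N^{1-2\eta}/3>n^{1-\eps}$. In particular, neither $v$ nor $u$ is rescued when $B<1$, and so at most $(N^\eta+2)B\le n^\eps B$ banks are rescued in total.

It remains to bound the increase of the payments to $w$. It equals $\delta R\Delta/(Q|T|)$ if $v$ stays in default. If $v$ becomes solvent, it is at most $R$, and then $\Delta\ge J|T|$. In both cases it is at most
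\[
 \frac{R\,\Delta}{J|T|}\le\frac{3N^{-\eta}}{1-\delta}\cdot B\le\eps B. \qedhere
\]
\end{proof}

\subsection{Self-Fulfilling Defaults and Shocks}

Rescuing \emph{all} banks in the clearing state is easy, since it suffices to cover the deficit that each bank has when all claims are paid in full. This relies on the banks coordinating on the best fixed point. Jackson and Pernoud~\cite{JP24} ask for solvency in every fixed point, or equivalently, in the minimal clearing state. The cyclic graph $G^\circ$ determines the approximability of this problem.

We call a family of networks \emph{bounded} if all liabilities, all external assets, and the degrees of all banks except one outside creditor are bounded by a constant that depends only on $\delta$.

\begin{theorem}
\label{thm:freeze}
Fix a rational $\delta\in[0,1)$ and $\eps\in(0,1/2)$. For the minimal clearing state in bounded networks, it is \classNP-hard to distinguish the following cases.
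\begin{enumerate}
\item A bailout of size at most $n^\eps$ makes all banks solvent.
\item After every bailout of size $B$, at most $n^\eps B$ banks other than the outside creditor are solvent.
\end{enumerate}
Hence, for every $\eps>0$, the cheapest bailout that makes all banks solvent in every fixed point is \classNP-hard to approximate within $n^{1-\eps}$.
\end{theorem}
\begin{proof}
Apply Theorem~\ref{thm:cascade} with parameter $\eta=\eps/2$ and consider $\calF(G^\circ)$, which has $n=N+1$ banks. If $\varphi$ is satisfiable, give $2J$ to every seed. By Lemma~\ref{lem:banks}, this bailout of size at most $2JN^\eta\le n^\eps$ makes all banks solvent. Otherwise, after a bailout $\vecy$ of size $B$, all solvent node banks lie in the closure of the nodes with $y_b\ge1$. This closure has at most $N^\eta B$ elements.
\end{proof}

Reversing the roles of solvency and default gives the same bound for stress tests.

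\begin{theorem}
\label{thm:shock}
Fix a rational $\delta\in[0,1)$ and $\eps\in(0,1/2)$. For bounded networks in which all banks are solvent, it is \classNP-hard to distinguish the following cases.
\begin{enumerate}
\item A shock of size at most $n^\eps$ drives all banks except the outside creditor into default.
\item Every shock of size $B$ causes at most $n^\eps B$ defaults.
\end{enumerate}
Hence, for every $\eps>0$, the smallest shock that ruins all debtors is \classNP-hard to approximate within $n^{1-\eps}$.
\end{theorem}
\begin{proof}
We use the network of the previous proof, but with external assets
\[
 a^x_b=L-i_bQ+\theta_bJ-1 .
\]
If all claims are paid in full, then all banks are solvent, so this is the clearing state. After a shock $\vecy$, a node bank $b$ with $j$ predecessors in default has gross assets at most $L+(\theta_b-j)J-1-y_b$. It is in default if $y_b=\theta_bJ$ or $j\ge\theta_b$. If $\varphi$ is satisfiable, we set $y_b=\theta_bJ\le a^x_b$ for every seed $b$. This shock has size at most $2JN^\eta\le n^\eps$ and ruins all node banks.

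Suppose $\varphi$ is unsatisfiable, and consider a shock $\vecy$ of size $B$. Let $U$ be the set of nodes with $y_b\ge1$, and let $A$ consist of $U$ and all its successors in $G^\circ$. Then $|A|\le3B$. Define $r_b=0$ on $U$, $r_b=\delta(1-1/Q)$ on $\cl(A)\setminus U$, and $r_b=1$ elsewhere. We verify $\vecr\le\Phi(\vecr)$.

A node bank $b\notin U$ keeps external assets of at least $L-2Q$, so $\Phi(\vecr)_b\ge\delta(1-1/Q)$. A node bank $b\notin\cl(A)$ has no predecessor in $U$ and at most $\theta_b-1\le1$ predecessors in $\cl(A)$. Such a predecessor pays at least $Q-J-1$. Thus, the gross assets of $b$ under $\vecr$ are at least
\[
 L+\theta_bJ-2-(\theta_b-1)(J+1)\ge L+J-3\ge L,
\]
and $\Phi(\vecr)_b=1$. Hence, the clearing state lies above $\vecr$. At most $|\cl(A)|\le3N^\eta B\le n^\eps B$ banks are in default.
\end{proof}

\section{Extensions and Open Problems}

We have shown that the trivial algorithms for bailouts, shocks and target sets are optimal up to a factor $n^\eps$, unless $\classP=\classNP$. We close with two further consequences and with the limits of our construction.

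\paragraph{Unbounded Returns.}
In~\cite{HHW25} the authors also consider returns that are not limited by the external assets of the buyer. Without default cost, they compute optimal trades by linear programming, also under the constraint that the buyer is not harmed. They ask whether this extends to default cost. In the proof of Theorem~\ref{thm:rescue}, $w$ can afford all claims against $u$ at their full liability, so its external assets impose no restriction. Thus, there is no such extension for any fixed rational $\delta<1$, unless $\classP=\classNP$.

\paragraph{Minimum Keys.}
Regard the nodes of $G^\circ$ as attributes of a database. A node $b$ with threshold 1 gives a functional dependency $b'\to b$ for each predecessor $b'$. A node with threshold 2 gives one dependency with both predecessors on the left. The attribute sets that determine all attributes are exactly the target sets. Theorem~\ref{thm:cascade} therefore implies the following.

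\begin{corollary}
For every $\eps>0$, a minimum-cardinality key for functional dependencies on $n$ attributes is \classNP-hard to approximate within $n^{1-\eps}$, even if every dependency has at most two attributes on its left side.
\end{corollary}

\paragraph{Short Cascades.}
Our circuits have polynomial depth and reuse intermediate results. Hence, Corollary~\ref{cor:mmsa} does not cover monotone formulas, and our networks contain long chains of debt. It is an interesting open problem to determine the best approximation ratio for rescues when all paths have bounded length. The algorithms for circuits of constant depth in~\cite{CMV23} suggest that a polynomial improvement over Proposition~\ref{prop:upper} might be possible there. It would also be valuable to identify properties of real interbank networks that exclude our construction and allow good approximations.

\begin{thebibliography}{99}

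\bibitem{ABMP01}
M.~Alekhnovich, S.~Buss, S.~Moran, and T.~Pitassi.
Minimum propositional proof length is NP-hard to linearly approximate.
\emph{J. Symb. Log.}, 66(1), 2001.

\bibitem{BBLN18}
P.~Balister, B.~Bollob\'as, J.~Lee, and B.~Narayanan.
Line percolation.
\emph{Random Struct. Algorithms}, 52(4), 2018.

\bibitem{BHH26}
L.~Besting, M.~Hoefer, and L.~Huth.
Computing Tarski fixed points in financial networks.
arXiv:2602.16387, 2026.

\bibitem{CNW16}
M.~Charikar, Y.~Naamad, and A.~Wirth.
On approximating target set selection.
In \emph{Proc. APPROX/RANDOM}, 2016.

\bibitem{Chen09}
N.~Chen.
On the approximability of influence in social networks.
\emph{SIAM J. Discrete Math.}, 23(3), 2009.

\bibitem{CMV23}
E.~Chlamt\'a\v{c}, Y.~Makarychev, and A.~Vakilian.
Approximating red-blue set cover and minimum monotone satisfying assignment.
In \emph{Proc. APPROX/RANDOM}, 2023.

\bibitem{DS04}
I.~Dinur and S.~Safra.
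On the hardness of approximating label-cover.
\emph{Inf. Process. Lett.}, 89(5), 2004.

\bibitem{EW21}
B.~Egressy and R.~Wattenhofer.
Bailouts in financial networks.
arXiv preprint, 2021.

\bibitem{EN01}
L.~Eisenberg and T.~Noe.
Systemic risk in financial systems.
\emph{Manag. Sci.}, 47(2), 2001.

\bibitem{FKS84}
M.~Fredman, J.~Koml\'os, and E.~Szemer\'edi.
Storing a sparse table with $O(1)$ worst case access time.
\emph{J. ACM}, 31(3), 1984.

\bibitem{GUV09}
V.~Guruswami, C.~Umans, and S.~Vadhan.
Unbalanced expanders and randomness extractors from Parvaresh--Vardy codes.
\emph{J. ACM}, 56(4), 2009.

\bibitem{HK16}
B.~Hemenway and S.~Khanna.
Sensitivity and computational complexity in financial networks.
\emph{Algorithmic Finance}, 5(3--4), 2016.

\bibitem{Hirahara22}
S.~Hirahara.
NP-hardness of learning programs and partial MCSP.
In \emph{Proc. FOCS}, 2022.

\bibitem{HHW25}
M.~Hoefer, L.~Huth, and L.~Wilhelmi.
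Fractional claims trades and donations in financial networks.
arXiv preprint, February 2025.

\bibitem{HVW24}
M.~Hoefer, C.~Ventre, and L.~Wilhelmi.
Algorithms for claims trading.
In \emph{Proc. STACS}, 2024. arXiv:2402.13627.

\bibitem{JP24}
M.~Jackson and A.~Pernoud.
Credit freezes, equilibrium multiplicity, and optimal bailouts in financial networks.
\emph{Rev. Financ. Stud.}, 37(7), 2024.

\bibitem{KKT03}
D.~Kempe, J.~Kleinberg, and \'E.~Tardos.
Maximizing the spread of influence through a social network.
In \emph{Proc. KDD}, 2003.

\bibitem{KM22}
A.~Klages-Mundt and A.~Minca.
Optimal intervention in economic networks using influence maximization methods.
\emph{Eur. J. Oper. Res.}, 300(3), 2022.

\bibitem{Marx13}
D.~Marx.
Completely inapproximable monotone and antimonotone parameterized problems.
\emph{J. Comput. Syst. Sci.}, 79(1), 2013.

\bibitem{NW15}
Z.~Nie and A.~Wang.
Hilbert functions and the finite degree Zariski closure in finite field combinatorial geometry.
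\emph{J. Comb. Theory A}, 134, 2015.

\bibitem{PK22}
M.~Papachristou and J.~Kleinberg.
Allocating stimulus checks in times of crisis.
In \emph{Proc. WWW}, 2022.

\bibitem{RV13}
L.~C.~G. Rogers and L.~A.~M. Veraart.
Failure and rescue in an interbank network.
\emph{Manag. Sci.}, 59(4), 2013.

\bibitem{Umans99}
C.~Umans.
Hardness of approximating $\Sigma_2^p$ minimization problems.
In \emph{Proc. FOCS}, 1999.

\end{thebibliography}

\end{document}
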